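\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\bra}[1]{\langle#1\rvert}
\newcommand{\ep}{\varepsilon}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}

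\title[No generic speedup for Markov processes]{No generic speedup for Markov processes, by lifting or by quantum computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lifting and quantum walks both suggest that a detailed balanced Markov process with spectral gap $\delta$ can be brought to equilibrium in time $\delta^{-1/2}$, up to logarithms of the size of the state space. We prove that no black-box method achieves this. Sampling from the stationary law $\pi$ of a sparse reversible Markov chain requires $\Omega(\delta^{-1}\log(1/\pi_{\min}))$ quantum queries to the chain, which is the cost of running it classically. This answers in the negative, in the query model, Richter's question (2007) on the quadratic quantum speedup of mixing. The bound applies to the number of adaptive rounds, even if each round contains exponentially many queries. It also applies to Lindbladians: lifts built from the chain at a bounded query rate, with polynomially bounded prefactors and inverse stationary weights, have worst-case convergence rate $\Or(\delta)$ rather than $\sqrt{\delta}$. The proof shows that, on a random cover of a Markov chain, a quantum process can do no more than run the underlying chain for a random number of steps. As applications, we obtain the sharp bound $\Omega(\delta^{-1}\log(1/\ep))$ for classical warm starts, and bounds linear in the inverse gap for chains without bottlenecks and for Gibbs states of black-box Hamiltonians.
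\end{abstract}

\maketitle

\section{Introduction}

Markov chain Monte Carlo samples from a probability law $\pi$ by running a reversible chain until it is close to equilibrium. Quantum Gibbs samplers do the same for thermal states with detailed balanced Lindbladians \cite{CKG23,DLL24}. In both cases a spectral gap $\delta$ guarantees convergence in time
\begin{equation}\label{eq:classical}
\Or\big(\delta^{-1}\log(1/\pi_{\min})\big),
\end{equation}
where $\pi_{\min}$ is the smallest stationary weight. State spaces are usually exponentially large, so the logarithmic dependence on $\pi_{\min}$ is essential. Two lines of research have tried to keep this dependence while replacing $\delta^{-1}$ by $\delta^{-1/2}$.

The first is \emph{lifting}, which enlarges the state space and gives up detailed balance \cite{DHN00,CLP99}. Eberle and L\"orler \cite{EL24} developed this idea for diffusions, where the underdamped Langevin equation attains the square-root rate for convex potentials \cite{CLW23}. Li and Lu \cite{LL25} carried it over to quantum Markov semigroups (QMS). They showed that a second-order lift converges at rate at most of order $\sqrt\delta$, and they constructed lifts attaining this rate under an intertwining condition. They asked for optimal lifts of general reversible chains and general detailed balanced QMS.

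The second line is based on \emph{quantum walks} \cite{AAKV01}. Szegedy's walk \cite{Sze04} has a phase gap of order $\sqrt\delta$. It gives a quadratic speedup when one already holds a coherent state with large overlap with $\sum_x\sqrt{\pi(x)}\ket{x}$, or a suitable annealing schedule \cite{MNRS11,WA08}. Richter \cite{Ric07} asked whether every reversible chain can be sampled in quantum time
\begin{equation}\label{eq:conj}
\Or\big(\delta^{-1/2}\log(1/\pi_{\min})\big),
\end{equation}
and proved this for periodic lattices. The generic quadratic speedup has since served as a working conjecture \cite{DB15}; see \cite{LS22} for a more recent account. To our knowledge it has remained open.

The two programs share one question: \emph{is there a general procedure which, given access to the transitions of a detailed balanced Markov process, reaches its equilibrium faster than the process itself?} We show that there is none.

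\subsection{Contribution and Outline}
The paper has three parts.

\smallskip
\noindent (1) In Section~\ref{sec:model} we formulate the problem and state the main results. A query at a state $x$ returns $\pi(x)$ and the row $P(x,\cdot)$ of the transition matrix, and queries may be made in superposition. Theorem~\ref{thm:sampling} shows that the quantum query complexity of sampling is
\[
\Theta\big(\delta^{-1}\log(1/\pi_{\min})\big),
\]
for all gaps between a small constant and a small power of $\pi_{\min}$. Thus \eqref{eq:conj} is false, and \eqref{eq:classical} cannot be improved by more than a constant factor. Theorem~\ref{thm:lindblad} gives the same bound for Lindbladians whose Hamiltonians and jumps are built from queries. It implies that a general construction of lifts has worst-case $L^2$ rate
\[
\nu=\Or(\delta)
\]
per query, under mild assumptions on its prefactor and its invariant state (Corollary~\ref{cor:lift}).

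\smallskip
\noindent (2) In Section~\ref{sec:cover} we prove the general principle behind these bounds. Take any symmetric chain $Q$, replace each of its states by a large fiber, connect the fibers at random according to $Q$, and give the vertices random names. Theorem~\ref{thm:cover} states that, after $r$ rounds of quantum queries, the fiber of the output has approximately the law
\begin{equation}\label{eq:mixture}
\sum_{k=0}^r\mu_k\,Q^k(a_0,\cdot),\qquad \mu_k\ge0,
\end{equation}
where $a_0$ is the starting fiber and the weights do not depend on $Q$. Positivity is the decisive feature. A Chebyshev polynomial of degree $r$ resolves a gap of order $r^{-2}$, whereas a mixture of powers resolves only a gap of order $r^{-1}$.

\smallskip
\noindent (3) In Section~\ref{sec:app} we make specific choices of $Q$. A slowed expander proves the results of Section~\ref{sec:model}. A two-state chain shows that classical warm starts do not restore the speedup (Theorem~\ref{thm:warm}). A cycle gives hard instances without bottlenecks, for which fast lifts exist but cannot be found (Theorem~\ref{thm:cycle}). Finally, an embedding in the hypercube gives a lower bound for Gibbs state preparation that is linear in the inverse gap of the Davies generator (Theorem~\ref{thm:gibbs}).

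\subsection{Other related works}
Earlier lower bounds on quantum mixing concern restricted dynamics or a harder task. Conductance bounds apply to local evolutions that preserve the target \cite{CLP99,AAKV01,AST18}. They do not constrain general algorithms, which may amplify the amplitude on a bottleneck. The hardness of index erasure \cite{AMRR11} concerns the preparation of coherent samples. On the algorithmic side, fast-forwarding and seed sets \cite{AS19,Ape19} improve the dependence on the gap at a cost polynomial in the size of the state space. Quadratic improvements for quantum Gibbs samplers use a coherent warm start or annealing \cite{LJL26,FLTZ26}. Our results show that some extra cost or resource of this kind is necessary.

Random vertex names come from the welded tree problem \cite{CCD03}, and we record them with a variant of Zhandry's compressed oracle \cite{Zha19}. The closest uses of this technique are the recent lower bounds for path finding in welded trees \cite{CCCG26,MP26}, which build on \cite{Car25}. In particular, \cite{CCCG26} answers inverse queries to a sparse labeling by a database lookup and describes databases by words in the edge colors. An estimate like \eqref{eq:CS} appears in \cite[Lemma 2.8]{Car25}.

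We also interpolate in the inverse of a size parameter, as in \cite{Zha12,CGTV24}. Ambainis, Childs and Liu \cite{ACL11} used related rational functions to bound the quantum complexity of expansion testing; see also \cite{KSS26}. The new step here is to record only the names, in a way that makes sense on graphs of every size. The graph itself can then be treated by interpolation, and this yields the positive mixture \eqref{eq:mixture}.

\section{Black-box sampling and lifting}\label{sec:model}

We use the following notation. Let $\Sigma=\{0,1\}^n$, $N=2^n$, $[m]=\{1,\dots,m\}$ and $(x)_k=x(x-1)\cdots(x-k+1)$. The spectral gap of a reversible transition matrix $P$ is $\lambda(P)=1-\lambda_2(P)$. A Lindbladian $\mc L$ acts on observables and its adjoint $\mc L^\dag$ acts on states. For a full-rank state $\sigma$ with smallest eigenvalue $\sigma_{\min}$, we put $\norm{X}_{2,\sigma}=\norm{\sigma^{1/4}X\sigma^{1/4}}_{\rm HS}$. All Hilbert spaces are finite-dimensional, and all constants implicit in $\Or$, $\Omega$ and $\Theta$ are absolute.

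\subsection{Query algorithms and black-box Lindbladians}
A function $f$ from $\Sigma$ to bit strings of a fixed length defines the oracle $O_f\ket{x,z}=\ket{x,z\oplus f(x)}$. An object is called \emph{fixed} if it does not depend on $f$.

\begin{definition}[Query algorithms]
An \emph{$(r,p)$-circuit} is a product $U_rO_f^{\otimes p}U_{r-1}\cdots O_f^{\otimes p}U_0$, where the $U_j$ are fixed unitaries on a workspace containing $p$ pairs of query and answer registers. An \emph{$(r,p)$-algorithm} applies such a circuit to a fixed state and measures an output register $\C^\Sigma$ in the standard basis.
\end{definition}

Thus $r$ is the number of rounds, and $p=1$ is the usual query model. Randomness and intermediate measurements are included by purification. Controlled or omitted queries are included because $O_f$ acts trivially when the answer register is in the uniform superposition. A \emph{block} of a circuit $U$ is an operator $J^*UJ'$ with fixed isometries $J$ and $J'$.

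\begin{definition}[Black-box Lindbladians]\label{def:bbl}
A \emph{$(b,p,\Lambda)$-Lindbladian}, where $b\ge1$ and $\Lambda>0$, is an oracle-dependent generator on $\mathfrak H=\mathfrak H_A\otimes\C^\Sigma$ of the form
\begin{equation}\label{eq:bbl}
\mc L=\mc L_0+\Lambda\mc L_1,\qquad \mc L_1(X)=i[H,X]+\sum_j\Big(L_j^*XL_j-\tfrac12\{L_j^*L_j,X\}\Big).
\end{equation}
Here $\mc L_0$ is any fixed Lindbladian, $H$ is the self-adjoint part of a block of a $(b,p)$-circuit, and the column $\sum_j\ket j\otimes L_j$ is a block of a $(b,p)$-circuit. The \emph{output at time $t$} is obtained by evolving a fixed state and measuring $\C^\Sigma$.
\end{definition}

We call $b\Lambda$ the \emph{query rate}. Some normalization is needed, since a generator can always be multiplied by a constant. There is no restriction on the ancilla $\mathfrak H_A$ or on the strength of $\mc L_0$, and neither locality nor detailed balance is assumed.

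We will often use the following reduction. If $f'(x)$ is a fixed function of $(x,f(x))$, then one round of queries to $f'$ is implemented exactly by two rounds of queries to $f$: compute $f(x)$ in a scratch register, use it, and uncompute it. This doubles $r$, respectively $b$.

\begin{definition}[Classes of chains]\label{def:classes}
Consider irreducible reversible transition matrices $P$ on sets $\Sigma_P\subset\Sigma$ containing the zero string, with stationary law $\pi$, such that
\[
P(x,x)\ge\tfrac12,\qquad \lambda(P)\ge\delta,\qquad \pi_{\min}\ge2^{-4n},
\]
each row has at most ten nonzero entries, and all values of $P$ and $\pi$ are fractions with denominators at most $2^{4n}$. Let $\mc C_{\rm full}$ consist of those with $\Sigma_P=\Sigma$, and $\mc C_{\rm sym}$ of the symmetric ones. The oracle $f_P(x)$ encodes $\pi(x)$ and the positions and values of the nonzero entries of row $x$. It equals $0$ for $x\notin\Sigma_P$.
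\end{definition}

In $\mc C_{\rm full}$ the state space is known and the weights are not. In $\mc C_{\rm sym}$ the task is to sample uniformly from a set with one known element, as in combinatorial applications.

\begin{remark}[Scope of the model]
A step of Szegedy's walk costs $\Or(1)$ queries. The lift of a symmetric chain in \cite[Section 4.2]{LL25} has off-diagonal Hamiltonian entries $\sqrt{P(x,y)/2}$ and a dephasing term, which we may take as $\mc L_0$. By the block encoding of sparse matrices \cite{GSLW19}, it has the form \eqref{eq:bbl} with $b\Lambda=\Or(1)$, for every damping strength.

The model also covers procedures whose input is a detailed balanced QMS. The jumps $\sqrt{P(x,y)}\ket y\bra x$ define a generator that acts as $P-I$ on diagonal matrices and as $-\mathrm{id}$ on matrices with zero diagonal. It is GNS detailed balanced with gap $\lambda(P)$, and its column of jumps is a block of a $(2,1)$-circuit.
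\end{remark}

\subsection{Bounds on mixing times and convergence rates}
Throughout, $c>0$ is a sufficiently small absolute constant and $\mc C$ is either of the classes in Definition~\ref{def:classes}. The results of this subsection and of Section~\ref{sec:app} hold in the following range.

\begin{assumption}\label{ass:range}
The parameters satisfy $n\ge1/c$, $\;2^{-cn}\le\delta\le c$, and $1\le p\le2^{cn}$.
\end{assumption}

Restrictions of this type are unavoidable, since $2^n$ queries reveal the whole chain.

\begin{theorem}[Sampling]\label{thm:sampling}
For every $(r,p)$-algorithm with $r\le cn/\delta$, there is $P\in\mc C$ for which the law of the output has total variation distance at least $1-2^{-cn}$ from $\pi$.
\end{theorem}

Running the chain from the zero string for $\lceil\delta^{-1}\log(4/\pi_{\min})\rceil=\Or(n/\delta)$ steps gives distance at most $1/4$ \cite[Chapter 12]{LP17}. Hence the classical and quantum query complexities are both $\Theta(n/\delta)$. Taking $\delta=2^{-cn}$ excludes every bound of the form $\delta^{-1+\alpha}\,\mathrm{polylog}(1/\pi_{\min})$ with $\alpha>0$. Estimating an expectation is no easier than sampling.

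\begin{corollary}[Expectations]\label{cor:mean}
Suppose that each query also returns the value of a function $g:\Sigma\to\{0,1\}$. No $(r,p)$-algorithm with $r\le cn/\delta$ distinguishes $g=0$ from $\pi(g)\ge1/2$ with success probability $2/3$ for all $P\in\mc C$ and all such $g$.
\end{corollary}

\begin{theorem}[Dissipative dynamics]\label{thm:lindblad}
For every $(b,p,\Lambda)$-Lindbladian with $b\le c/\delta$, every fixed initial state and every $t\le cn/(b\Lambda\delta)$, there is $P\in\mc C$ for which the output at time $t$ has total variation distance at least $1-2^{-cn}$ from $\pi$.
\end{theorem}

These three statements are proved in Section~\ref{sec:expander}. We deduce here the consequence for lifts.

\begin{corollary}[Convergence rate of lifts]\label{cor:lift}
Consider a $(b,p,\Lambda)$-Lindbladian with $b\le c/\delta$, and let $C_0\ge1$ and $\nu,\theta>0$. Suppose that, for every $P\in\mc C$, the evolution preserves the states supported on $\mathfrak H_A\otimes\C^{\Sigma_P}$. Suppose also that the restricted QMS $\mc P_t$ has an invariant state $\sigma$ with output law $\pi$ and $\sigma_{\min}\ge\theta$, and that
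\[
\norm{\mc P_tX-\tr(\sigma X)\one}_{2,\sigma}\le C_0e^{-\nu t}\norm{X-\tr(\sigma X)\one}_{2,\sigma}\quad\text{for all $X$ and $t\ge0$}.
\]
Then
\[
\nu\le\frac{\log(2C_0\theta^{-1/2})}{cn}\;b\Lambda\,\delta .
\]
In particular, $\nu=\Or(b\Lambda\delta)$ if $C_0/\theta\le2^{\Or(n)}$.
\end{corollary}

\begin{proof}
In operator norm, $\theta^{1/2}\norm Z\le\norm Z_{2,\sigma}\le\norm Z$. Apply the hypothesis to the projections onto subsets of $\Sigma_P$. Starting from a fixed state supported on $\mathfrak H_A\otimes\ket0$, the output at time $t$ is then within $C_0\theta^{-1/2}e^{-\nu t}$ of $\pi$ for every $P$. By Theorem~\ref{thm:lindblad}, this number is at least $1/2$ for $t=cn/(b\Lambda\delta)$.
\end{proof}

Under these assumptions, a general construction with the optimal rate $\nu=\Theta(\sqrt\delta)$ of \cite{LL25} must have query rate $\Omega(\delta^{-1/2})$, which cancels the gain.

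\section{Quantum dynamics on random covers}\label{sec:cover}

\subsection{General framework}
Let $\mathbb F$ be the free group on $s_1,s_2,s_3$. Its elements are the reduced words in the six letters $s_i^{\pm1}$. By a \emph{graph} $G$ we mean a finite set $V$ with a root $o$ and three permutations, again denoted by $s_i$ and written on the right. Thus $vw\in V$ is defined for $v\in V$ and $w\in\mathbb F$.

A \emph{labeling} is a map $\ell:V\to\Sigma\cup\{\bot\}$. It defines an oracle $f_{G,\ell}$ as follows. If $\ell^{-1}(x)$ consists of a single vertex $v$, then $f_{G,\ell}(x)$ is a nonzero string encoding the ordered list of the six values $\ell(vs_i^{\pm1})$. Otherwise $f_{G,\ell}(x)=0$.

\begin{definition}[Random cover]\label{def:cover}
A \emph{base} consists of a finite set $B$, a point $a_0\in B$, a symmetric stochastic matrix $Q$ on $B$, and a positive integer $M$ such that $MQ$ has integer entries. Put $Q_1=Q$ and $Q_2=Q_3=I$. For a positive multiple $m$ of $M$, let
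\[
V=B\times[m],\qquad o=(a_0,1),\qquad h(a,j)=a.
\]
The \emph{random cover} $G_m$ has independent permutations $s_1,s_2,s_3$. Each $s_i$ is uniform among the permutations that send exactly $mQ_i(a,a')$ points of the fiber $h^{-1}(a)$ to the fiber $h^{-1}(a')$, for all $a,a'\in B$.
\end{definition}

For $\phi:B\to[-1,1]$ and a labeling $\ell$, set $\hat\phi(x)=\phi(h(v))$ if $\ell^{-1}(x)=\{v\}$, and $\hat\phi(x)=0$ otherwise. The next definition lets us treat circuits and Lindbladians together.

\begin{definition}
A \emph{process of depth $r$ and width $p$} is either an $(r,p)$-algorithm with $r\ge1$, or a $(b,p,\Lambda)$-Lindbladian run from a fixed state for a time $t$ such that $2b(\lceil22\Lambda t\rceil+n)\le r$.
\end{definition}

\begin{theorem}[Covering principle]\label{thm:cover}
For every process of depth $r$ and width $p<N$, there are $\mu_0,\dots,\mu_r\ge0$ with $\sum_k\mu_k\le1$ and the following property. Take any base and any multiple $m$ of $M$ with $|B|m\le\sqrt N$. Let $\ell:V\to\Sigma$ be a uniformly random injection with $\ell(o)=0$, independent of $G_m$, and let $Y$ be the output of the process with oracle $f_{G_m,\ell}$. Then, for all $\phi:B\to[-1,1]$,
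\begin{equation}\label{eq:cover}
\Big|\E\,\hat\phi(Y)-\sum_{k=0}^r\mu_k\,(Q^k\phi)(a_0)\Big|=\Or\Big(\frac{M(pr)^8}{m}+r|B|m\sqrt{\frac pN}\Big).
\end{equation}
\end{theorem}

We would like to let $m\to\infty$, since $G_m$ then looks like a tree that carries no information about $Q$. This cannot be done directly, because the process has only $N$ names available. We therefore first replace the oracle by one that assigns names as they are needed.

\subsection{Recording the labels}
Fix a graph $G$. The \emph{database} is the space $(\C^{\Sigma\cup\{\bot\}})^{\otimes V}$, with one cell for each vertex and a basis $\ket\ell$ indexed by labelings. One round of queries controlled by the database is
\[
\bO_G=\sum_\ell O_{f_{G,\ell}}^{\otimes p}\otimes\ket\ell\bra\ell .
\]
For $S\subsetneq\Sigma$, let $\ket{+_S}$ be the uniform superposition over $\Sigma\setminus S$, and define on one cell
\[
C_S=I-(\ket\bot-\ket{+_S})(\bra\bot-\bra{+_S}).
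\]
This reflection exchanges $\ket\bot$ and $\ket{+_S}$ and fixes $\ket x$ for $x\in S$. The unit normals of $C_S$ and $C_\emptyset$ have inner product $\frac12(1+\sqrt{1-|S|/N})\ge\sqrt{1-|S|/N}$. Hence
\begin{equation}\label{eq:CS}
\norm{C_S-C_\emptyset}\le2\sqrt{|S|/N},\qquad \norm{C_S^{\otimes V}-C_\emptyset^{\otimes V}}\le2|V|\sqrt{|S|/N}.
\end{equation}
For a content $\bx=(x_1,\dots,x_p)$ of the query registers, put $S(\bx)=\{x_1,\dots,x_p\}$ and define
\[
\bC=\sum_{\bx}\ket\bx\bra\bx\otimes C_{S(\bx)}^{\otimes V},\qquad \widetilde\bO_G=\bC\,\bO_G\,\bC .
\]
The operator $\widetilde\bO_G$ is a self-adjoint unitary.

The \emph{recorded process} is obtained by replacing every round of queries by $\widetilde\bO_G$. For a Lindbladian, this is done inside the circuits that define $H$ and $L_j$, and the result is a Lindbladian on the tensor product of $\mathfrak H$ and the database. The database starts in $\ket{\ell_0}$, where $\ell_0(o)=0$ and $\ell_0(v)=\bot$ for $v\ne o$. Let $\rho_G$ be the final joint state. It is a density operator for every graph $G$, however large $|V|$ is.

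With $y$ denoting the content of the output register, define the mutually orthogonal projections
\[
\Pi_v=\sum_{y\in\Sigma}\ket y\bra y\otimes\sum_{\ell:\ \ell^{-1}(y)=\{v\}}\ket\ell\bra\ell,\qquad v\in V.
\]
When $V=B\times[m]$, put $\Pi_\phi=\sum_v\phi(h(v))\Pi_v$, so that $\norm{\Pi_\phi}\le1$.

\begin{lemma}[Soundness]\label{lem:sound}
Fix a graph $G$ on $V=B\times[m]$ with $|V|\le\sqrt N$, and choose $\ell$ as in Theorem~\ref{thm:cover}. Then
\[
\big|\E\,\hat\phi(Y)-\tr(\Pi_\phi\rho_G)\big|=\Or\big(r|V|\sqrt{p/N}\big).
\]
\end{lemma}

\begin{proof}
Put $\eta=4|V|\sqrt{p/N}$. Give the vertices other than $o$ independent uniform labels. The resulting labeling is injective except with probability at most $|V|^2/N\le\eta$, so this changes $\E\,\hat\phi(Y)$ by $\Or(\eta)$.

For independent labels, $\E\,\hat\phi(Y)$ is exactly the expectation of $\Pi_\phi$ in the process that uses $\bO_G$ and starts with the database $\ket0_o\otimes\ket{+_\emptyset}^{\otimes(V\setminus\{o\})}$. Indeed, $\Pi_\phi$ is block diagonal in $\ell$, and the diagonal block of the state at $\ell$ evolves with the oracle $f_{G,\ell}$.

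Conjugate this process by $\bC_0=C_\emptyset^{\otimes V}$, which commutes with all fixed operations. We compare the result with the recorded process in three places.
\begin{itemize}
\item The initial database vector differs from $\ket{\ell_0}$ by $\norm{C_\emptyset\ket0-\ket0}=\sqrt{2/N}$.
\item By \eqref{eq:CS}, each round satisfies $\norm{\bC_0\bO_G\bC_0-\widetilde\bO_G}\le\eta$.
\item Since $C_{\{y\}}$ commutes with $\ket y\bra y$, the observable $\Pi_\phi$ commutes with $\sum_y\ket y\bra y\otimes C_{\{y\}}^{\otimes V}$. Hence \eqref{eq:CS} gives $\norm{\bC_0\Pi_\phi\bC_0-\Pi_\phi}\le\eta$.
\end{itemize}
For an algorithm, these errors add up to $\Or(r\eta)$. For a Lindbladian, the two Hamiltonians are contractions at distance at most $b\eta$, and so are the two columns of jumps. The generators therefore differ by at most $6\Lambda b\eta$ as operators for the trace norm. By Duhamel's formula this contributes at most $6\Lambda tb\eta\le r\eta$.
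\end{proof}

We next show that the recorded process sees only small pieces of the graph. A \emph{pattern} $\Gamma=(W,\sim)$ is a nonempty finite set $W\subset\mathbb F$, closed under taking prefixes, together with an equivalence relation. We write $G\models\Gamma$ if
\[
ow=ow'\iff w\sim w'\qquad\text{for all }w,w'\in W.
\]
Each graph satisfies exactly one pattern on a given $W$. A pattern is \emph{trivial} if $\sim$ is equality.

\begin{lemma}[Locality]\label{lem:local}
There are real numbers $\alpha(\Gamma,w)$, depending only on the process, such that for every graph $G$,
\begin{equation}\label{eq:local}
\sum_{v\in V}\Big|\tr(\Pi_v\rho_G)-\sum_{\Gamma,w}\alpha(\Gamma,w)\,\one[G\models\Gamma,\ ow=v]\Big|\le\frac1N .
\end{equation}
The inner sum is over the patterns $\Gamma=(W,\sim)$ in which $|W|\le12pr+1$ and all words have length at most $r$, and over $w\in W$.
\end{lemma}

\begin{proof}
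\emph{Step 1: one round.} Fix $\bx$ and $\ell$, and let $S=S(\bx)$. Let $T$ be the set of vertices $v$ such that $\ell^{-1}(x)=\{v\}$ for some $x\in S$. Then $|T|\le p$. Put $T^+=\{vs_i^{\pm1}:v\in T,\ i=1,2,3\}$.

Consider the span of the labelings $\ell'$ with $\ell'^{-1}(x)=\ell^{-1}(x)$ for all $x\in S$. It is a tensor product of subspaces of the cells, each invariant under $C_S$. On this span, with query $\bx$, the operator $\bO_G$ involves only the answer registers and the cells in $T^+$. The reflections on all other cells commute with it and cancel. Thus, for every content $\bz$ of the answer registers,
\begin{equation}\label{eq:oneround}
\widetilde\bO_G\ket{\bx,\bz,\ell}=C_S^{\otimes T^+}\,\bO_G\,C_S^{\otimes T^+}\ket{\bx,\bz,\ell}.
\end{equation}

\emph{Step 2: local families of vectors.} Let $\Gamma=(W,\sim)$ be a pattern, and let $\zeta:W\to\Sigma\cup\{\bot\}$ be constant on classes. If $G\models\Gamma$, let $\ell_\zeta$ be the labeling equal to $\zeta(w)$ at $ow$ for $w\in W$, and to $\bot$ elsewhere. Let $\mc V_j$ be the span of the families
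\begin{equation}\label{eq:elementary}
G\longmapsto\one[G\models\Gamma]\;\ket\xi\otimes\ket{\ell_\zeta},
\end{equation}
where $\xi$ is a fixed workspace vector, $|W|\le6pj+1$, and the words of $W$ have length at most $j$. These spaces increase with $j$ and are respected by fixed linear maps between workspaces.

We claim that $\widetilde\bO_G$ maps $\mc V_j$ into $\mc V_{j+1}$. By linearity, consider a family \eqref{eq:elementary} in which the query and answer registers hold $\bx$ and $\bz$. The vertices of $T$ correspond to classes of $\Gamma$ that are determined by $\zeta$ and $\bx$. Choose a word $w$ in each such class and add the words $ws_i^{\pm1}$ to $W$. The new set $W'$ is closed under prefixes, has at most $|W|+6p$ elements, and contains words of length at most $j+1$.

Write $\one[G\models\Gamma]$ as the sum of $\one[G\models\Gamma']$ over the patterns $\Gamma'$ on $W'$ that extend $\Gamma$. Given $\Gamma'$, every cell that is read or changed in \eqref{eq:oneround} is a specified class of $\Gamma'$. The right side of \eqref{eq:oneround} is therefore a linear combination of vectors $\ket{\bx,\bz',\ell_{\zeta'}}$, with the same coefficients for all $G\models\Gamma'$. This proves the claim.

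\emph{Step 3: the final state.} Let $\mc R_j$ be the span of the families $G\mapsto\ket{\psi(G)}\bra{\psi'(G)}$ with $\psi,\psi'\in\mc V_j$. It is finite-dimensional and invariant under fixed superoperators on the workspace. The initial state lies in $\mc R_0$. We show that there is a self-adjoint $\rho'\in\mc R_r$ with
\begin{equation}\label{eq:trunc}
\norm{\rho_G-\rho'_G}_1\le1/N\quad\text{for all }G.
\end{equation}
For an algorithm, Step 2 allows us to take $\rho'=\rho$.

For a Lindbladian, expand $\rho_G$ in the Dyson series with free evolution $e^{t\mc L_0^\dag}$, which contracts the trace norm. The recorded version of $\mc L_1^\dag$ has norm at most $4$. It multiplies on each side by at most two blocks of $(b,p)$-circuits or their adjoints, so it maps $\mc R_j$ into $\mc R_{j+2b}$. The term of order $j$ therefore lies in $\mc R_{2bj}$ and has trace norm at most $(4\Lambda t)^j/j!$. This is at most $2^{-j}$ for $j\ge22\Lambda t$. Truncation at order $\lceil22\Lambda t\rceil+n$ gives \eqref{eq:trunc}.

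\emph{Step 4: measurement.} Take two families $\psi,\psi'$ of the form \eqref{eq:elementary} in $\mc V_r$, with word sets $W$ and $W'$. The pattern of $G$ on $W\cup W'$ determines both indicators. It also determines whether the two labelings agree, and which classes carry a label that occurs only once. Hence $\bra{\psi'}\Pi_v\ket\psi$ is a linear combination of the functions $\one[G\models\Gamma,\ ow=v]$, with $\Gamma$ a pattern on $W\cup W'$ and coefficients independent of $G$ and $v$. Note that $|W\cup W'|\le12pr+1$. By linearity $\tr(\Pi_v\rho'_G)$ has such an expansion, and we may take real parts of the coefficients. Now \eqref{eq:local} follows from \eqref{eq:trunc} and the orthogonality of the $\Pi_v$.
\end{proof}

\subsection{The limit of large covers}
For $w\in\mathbb F$, let $|w|_1$ be the number of letters $s_1^{\pm1}$ in $w$. For $k\ge1$, put $D_k(u)=\prod_{j=1}^k(1-ju)^{2k}$.

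\begin{lemma}\label{lem:rational}
Fix a base, a function $\phi$ on $B$, a pattern $\Gamma=(W,\sim)$ with $|W|\le k+1$, and $w\in W$. There is a polynomial $A$ of degree at most $4k^2$ such that, for all multiples $m>k$ of $M$,
\[
\E\big[\one[G_m\models\Gamma]\,\phi(h(ow))\big]=\frac{A(1/m)}{D_k(1/m)}.
\]
Moreover, $A(0)=(Q^{|w|_1}\phi)(a_0)$ if $\Gamma$ is trivial, and $A(0)=0$ otherwise.
\end{lemma}

\begin{proof}
Consider a partial injection of $V$ with $e_{aa'}$ arrows from the fiber of $a$ to the fiber of $a'$. It is contained in $s_i$ with probability
\begin{equation}\label{eq:partial}
\frac{\prod_{a,a'}(mQ_i(a,a'))_{e_{aa'}}}{\prod_a(m)_{e_{a\bullet}}(m)_{e_{\bullet a}}},
\end{equation}
where $\bullet$ denotes summation over an index. To see this, note that the denominator counts the ordered partial injections whose arrows join the prescribed fibers. The numerator counts those contained in a given admissible permutation. They all have the same probability, since the law of $s_i$ is invariant under composition on either side with permutations that preserve the fibers.

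Form the directed graph whose vertices are the classes of $\Gamma$, with an $i$-arrow from $[w']$ to $[w's_i]$ whenever both words lie in $W$. Repeated $i$-arrows are counted once. This graph is connected, so its numbers $\mathsf v$ of vertices and $\mathsf e$ of arrows satisfy $\mathsf v-1\le\mathsf e\le k$. If for some $i$ the $i$-arrows do not form a partial injection, then no graph satisfies $\Gamma$, and we take $A=0$.

Otherwise, $G_m\models\Gamma$ holds exactly when there is an injection of the classes into $V$ that sends the class of the empty word to $o$ and respects the arrows. Such an injection is unique. Let $\tau$ assign a point of $B$ to each class, with value $a_0$ at the root. There are $m^{-1}\prod_a(m)_{|\tau^{-1}(a)|}$ root-preserving injections with fibers $\tau$. Multiply this number by $\phi(\tau([w]))$ and by the three probabilities \eqref{eq:partial}, and sum over $\tau$. This gives the expectation in the statement.

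In the variable $u=1/m$, each summand is $u^{\mathsf e-\mathsf v+1}$ times a polynomial of degree at most $\mathsf v-1+\mathsf e$, divided by $2\mathsf e$ factors $1-ju$ with $0\le j<k$. The denominator divides $D_k$. This gives $A$, with degree at most $2k+2k^2\le4k^2$.

If $\Gamma$ is trivial, its graph is a tree. At $u=0$ the weight of $\tau$ is then the product of the entries $Q_i(a,a')$ along the arrows. These weights are the law of a Markov chain indexed by the tree and started at $a_0$. Since $Q$ is symmetric and $Q_2=Q_3=I$, we get $A(0)=(Q^{|w|_1}\phi)(a_0)$. For $\phi=1$ this shows that the trivial pattern on $W$ has probability tending to one. Every other pattern on $W$ therefore has $A(0)=0$.
\end{proof}

We also need a standard interpolation estimate, whose proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:markov}
Let $A$ be a real polynomial of degree at most $d$, where $d\ge1$, with $|A(1/m)|\le2$ for all multiples $m\ge2d^2M$ of $M$. Then $|A(1/m)-A(0)|\le16d^4M/m$ for all such $m$.
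\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix a graph $G_*$ in which the vertices $ow$ with $w$ of length at most $r$ are distinct. For example, take these words as vertices and extend each partial injection $w\mapsto ws_i$ to a permutation. For such words define
\[
\mu(w)=\tr(\Pi_{ow}\rho_{G_*}),\qquad \mu_j=\sum_{|w|_1=j}\mu(w).
\]
The $\mu_j$ are nonnegative, have sum at most one, and depend only on the process. Among the patterns in Lemma~\ref{lem:local}, the graph $G_*$ satisfies exactly the trivial ones. Hence
\begin{equation}\label{eq:mu}
\sum_w\Big|\mu(w)-\sum_{\Gamma\text{ trivial}}\alpha(\Gamma,w)\Big|\le\frac1N .
\end{equation}

Now fix a base and $\phi$, and put $k=12pr$ and $d=4k^2$. Define
\[
\Psi(m)=\sum_{\Gamma,w}\alpha(\Gamma,w)\,\E\big[\one[G_m\models\Gamma]\,\phi(h(ow))\big].
\]
By \eqref{eq:local}, $|\Psi(m)-\E\tr(\Pi_\phi\rho_{G_m})|\le1/N$. In particular, $|\Psi(m)|\le2$ for \emph{every} multiple $m$ of $M$, including those with $|B|m>N$.

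By Lemma~\ref{lem:rational}, $\Psi(m)=A(1/m)/D_k(1/m)$ for $m>k$, where $A$ has degree at most $d$. The same lemma and \eqref{eq:mu} give
\[
\Big|A(0)-\sum_j\mu_j(Q^j\phi)(a_0)\Big|\le\frac1N .
\]
For $m>k$ we have $0<D_k(1/m)\le1$ and $1-D_k(1/m)\le2k^3/m$. Thus Lemma~\ref{lem:markov} applies to $A$, and for $m\ge2d^2M$,
\[
|\Psi(m)-A(0)|\le|\Psi(m)|\big(1-D_k(1/m)\big)+|A(1/m)-A(0)|\le\frac{4k^3+16d^4M}{m}.
\]
Together with Lemma~\ref{lem:sound}, averaged over $G_m$, this proves \eqref{eq:cover} for $m\ge2d^2M$. For smaller $m$ the estimate is immediate, since its left side is at most $2$.
\end{proof}

\section{Examples and Applications}\label{sec:app}

Assumption~\ref{ass:range} is in force in this section. In particular, $n$ is large.

\subsection{Reversible chains from random covers}
Put $\kappa=10^{-5}$. We call a pair $s,s'$ of permutations of a finite set \emph{expanding} if
\[
\sum_v\big[(u(vs)-u(v))^2+(u(vs')-u(v))^2\big]\ge\kappa\sum_vu(v)^2\quad\text{whenever }\sum_vu(v)=0 .
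\]
The following classical fact is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:expand}
Two independent uniform permutations of $[m]$ are expanding with probability $1-\Or(m^{-1/2})$.
\end{lemma}

From now on we use Theorem~\ref{thm:cover} with
\begin{equation}\label{eq:params}
|B|\le2^{n/20},\qquad M,p,r\le2^{n/100},\qquad m=M\lceil2^{n/5}/M\rceil .
\end{equation}
The error in \eqref{eq:cover} is then $\Or(2^{-3n/100})$. We call a cover \emph{good} if $s_2,s_3$ are expanding on every fiber. By Lemma~\ref{lem:expand}, this fails with probability $\Or(2^{-n/20})$. We henceforth condition on the cover being good, and obtain
\begin{equation}\label{eq:working}
\E\,\hat\phi(Y)=\sum_{k=0}^r\mu_k(Q^k\phi)(a_0)+\Or(2^{-n/40}).
\end{equation}

For $u:V\to\mathbb R$, write $\mc E_G(u)=\sum_{i=1}^3\sum_v(u(vs_i)-u(v))^2$ and $\nabla u(v)=u(vs_1)-u(v)$. Norms of functions refer to counting measure.

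\begin{lemma}\label{lem:poincare}
If $G$ is a good cover and $\sum_vu(v)=0$, then $\lambda(Q)\norm u_2^2=\Or(\mc E_G(u))$.
\end{lemma}

\begin{proof}
Write $u=\bar u\circ h+g$, where $\bar u(a)$ is the mean of $u$ on the fiber of $a$. Goodness gives $\norm g_2^2\le\kappa^{-1}\mc E_G(u)$. By the definition of $s_1$,
\[
2\lambda(Q)\norm{\bar u\circ h}_2^2\le m\sum_{a,a'}Q(a,a')(\bar u(a)-\bar u(a'))^2=\norm{\nabla(\bar u\circ h)}_2^2\le\big(\norm{\nabla u}_2+2\norm g_2\big)^2 .
\]
The right side is $\Or(\mc E_G(u))$. Since $\lambda(Q)\le2$, the claim follows.
\end{proof}

Symmetric weights $\omega(x,y)\ge0$, with $\omega(x)=\sum_y\omega(x,y)$, define the reversible chain
\[
P(x,y)=\frac12\one[x=y]+\frac{\omega(x,y)}{2\omega(x)},\qquad\pi(x)\propto\omega(x).
\]
For a good cover with an injective labeling, let $\omega_G(\ell(v),\ell(v'))$ be the number of letters $s$ with $vs=v'$. Let $P^{\rm sym}$ be the resulting chain on $\ell(V)$.

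To obtain a chain on all of $\Sigma$, identify $\Sigma$ with $\{0,\dots,N-1\}$. Consider the binary tree in which $x\ge1$ has parent $x^-=\lfloor(x-1)/2\rfloor$ and depth $d(x)\le n$. Give the edge $\{x,x^-\}$ the weight $\omega_T(x,x^-)=8^{-d(x)}$. Let $P^{\rm full}$ be the chain with weights $\omega_G+\omega_T$. Below, $P$ denotes the chain corresponding to the class $\mc C$ under consideration.

\begin{lemma}\label{lem:chains}
There is an absolute constant $c_0\in(0,1]$ such that $P\in\mc C$ whenever $c_0\lambda(Q)\ge\delta$. The law $\pi$ is within $1/|V|$ of the uniform law on $\ell(V)$ in total variation, and $\pi\ge2/(3|V|)$ on $\ell(V)$. For given $|V|$, the value $f_P(x)$ is a fixed function of $(x,f_{G,\ell}(x))$.
\end{lemma}

\begin{proof}
We have $\omega_G(x)=6$ on $\ell(V)$ and $\sum_x\omega_T(x)\le2\sum_{d\ge1}4^{-d}=2/3$. The total weight does not depend on $G$ or $\ell$, and all weights are multiples of $8^{-n}$. Since $|V|\le2^{n/4+1}$, this gives every assertion except the bound on the gap. For $P^{\rm sym}$ that bound is Lemma~\ref{lem:poincare}.

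For $P^{\rm full}$, let $u:\Sigma\to\mathbb R$ have mean zero on $\ell(V)$. Put
\[
\mc E_T(u)=\sum_{x\ge1}8^{-d(x)}(u(x)-u(x^-))^2,\qquad Z=\sum_{x\ge1}8^{-d(x)}(u(x)-u(0))^2 .
\]
Each vertex has at most two children, so $\sum_{x\ge1}8^{-d(x)}(u(x^-)-u(0))^2\le Z/4$. The triangle inequality gives $\sqrt Z\le\sqrt{\mc E_T(u)}+\sqrt Z/2$, that is, $Z\le4\mc E_T(u)$. Moreover, $\omega_T(x)\le\frac54\,8^{-d(x)}$ for $x\ge1$, and $0\in\ell(V)$. Therefore
\[
\sum_x\omega(x)u(x)^2\le6\norm{u\circ\ell}_2^2+\tfrac52Z+\tfrac43u(0)^2\le8\norm{u\circ\ell}_2^2+10\,\mc E_T(u).
\]
By Lemma~\ref{lem:poincare}, this is $\Or(\lambda(Q)^{-1})$ times $\mc E_G(u\circ\ell)+\mc E_T(u)$, which is the Dirichlet form of the weights $\omega$. Hence $\lambda(P^{\rm full})=\Omega(\lambda(Q))$.
\end{proof}

\subsection{A slowed expander}\label{sec:expander}
For the sharp bound we need a base whose mixing time is of order $n/\lambda(Q)$.

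\begin{lemma}\label{lem:far}
For every integer $1\le K\le2^{n/200}$ there are a base satisfying \eqref{eq:params} and a set $F\subset B$ with
\[
\lambda(Q)\ge\frac{\kappa}{4K},\qquad\frac{|B\setminus F|}{|B|}=\Or(2^{-n/40}),
\]
such that every process of depth $r\le Kn/250$ and width $p$ satisfies
\[
\PP\big[Y\in\ell(F\times[m])\big]=\Or(2^{-n/160}).
\]
\end{lemma}

\begin{proof}
Let $q=\lfloor n/20\rfloor$ and $|B|=2^q$. By Lemma~\ref{lem:expand}, $B$ carries an expanding pair of permutations. Let $R$ be the simple random walk on the associated $4$-regular multigraph, so that $\lambda(R)\ge\kappa/4$. Put
\[
Q=(1-1/K)I+R/K,\qquad M=4K .
\]
Let $F$ be the set of points at distance greater than $q/4$ from $a_0$. Then $|B\setminus F|\le2\cdot2^{q/2}$.

In $k$ steps of $Q$, the number of steps of $R$ is binomial with parameters $k$ and $1/K$. For $k\le Kn/250\le Kq/12$, the exponential Markov inequality gives
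\[
Q^k(a_0,F)\le2^{-q/4}(1+1/K)^k\le2^{-q/4}e^{q/12}\le2^{-q/8}.
\]
Now apply \eqref{eq:working} with $\phi=\one_F$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sampling} and~\ref{thm:lindblad}]
Use Lemma~\ref{lem:far} with $K=\lfloor c_0\kappa/(4\delta)\rfloor$. Then $P\in\mc C$ by Lemma~\ref{lem:chains}. Implement each round of queries to $f_P$ by two rounds of queries to $f_{G,\ell}$. The resulting process has depth $2r\le2cn/\delta$ in the first theorem, and depth
\[
4b(\lceil22\Lambda t\rceil+n)\le96\,cn/\delta
\]
in the second. For small $c$, both are at most $Kn/250$.

Put $\Sigma_F=\ell(F\times[m])$. By Lemma~\ref{lem:far} and averaging, there is a good cover with a labeling for which the output lies in $\Sigma_F$ with probability $\Or(2^{-n/160})$. On the other hand, $\pi(\Sigma_F)=1-\Or(2^{-n/40})$. The total variation distance is therefore at least $1-2^{-cn}$.
\end{proof}

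\begin{proof}[Proof of Corollary~\ref{cor:mean}]
We use the same instances and the hybrid argument of \cite{BBBV97}. Run the algorithm with $g=0$. Let $\beta_j$ be the probability that measuring the query registers just before round $j$ gives at least one point of $\Sigma_F$. Stopping there and outputting one query register is an algorithm with at most $r$ rounds. Hence $\E\beta_j=\Or(p2^{-n/160})$, where the expectation is over the instance.

Changing $g$ to $\one_{\Sigma_F}$ one round at a time, beginning with the last, changes the purified final state by at most $2\sum_j\sqrt{\beta_j}$ in norm. The expectation of this sum is $\Or(r\sqrt p\,2^{-n/320})$, which is less than $1/10$ for small $c$. So for some instance the two acceptance probabilities differ by less than $1/3$, although $\pi(\Sigma_F)\ge1/2$.
\end{proof}

\subsection{Warm starts and chains without bottlenecks}
If $\pi_0\le3\pi$, copies of the coherent state $\sum_x\sqrt{\pi_0(x)}\ket x$ allow one to sample from $\pi$ to accuracy $\ep$ with $\delta^{-1/2}\,\mathrm{polylog}(1/\ep)$ queries \cite{Sze04,MNRS11}. With classical samples from $\pi_0$, the chain itself needs $\Or(\delta^{-1}\log(1/\ep))$ steps. This is optimal for quantum algorithms as well.

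\begin{theorem}[Warm starts]\label{thm:warm}
Let $\delta\le c/n$ and $2^{-cn}\le\ep\le1/10$. Suppose that an $(r,p)$-algorithm also receives $p$ independent samples from a law $\pi_0$. If its output is within $\ep$ of $\pi$ for all $P\in\mc C$ and all $\pi_0\le3\pi$, then $r\ge c\,\delta^{-1}\log(1/\ep)$.
\end{theorem}

\begin{proof}
Suppose that $r$ is smaller. Take $B=\{0,1\}$, $a_0=0$ and $Q(0,1)=1/K$, with $M=K=\lfloor c_0/\delta\rfloor\ge4$. By Lemma~\ref{lem:chains}, $P\in\mc C$, and the uniform law $\pi_0$ on the labels of the root fiber satisfies $\pi_0\le3\pi$.

Run $p$ lazy random walks in parallel from the root, using only $s_2^{\pm1}$ and $s_3^{\pm1}$. Since the fiber is expanding, after $\Or(n)$ rounds their joint law is within $2^{-n}$ of $\pi_0^{\otimes p}$. Feed these samples to the algorithm. We obtain a process of depth $r'=2r+\Or(n)$ for $f_{G,\ell}$, whose output is within $\ep+2^{-n}$ of $\pi$.

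Equation \eqref{eq:working} with $\phi=1$ gives $\sum_k\mu_k\ge1-\ep-\Or(2^{-n/40})$. The function $\phi(a)=(-1)^a$ has mean zero and eigenvalue $1-2/K$. Applying \eqref{eq:working} to it gives
\[
(1-2/K)^{r'}\sum_k\mu_k\le\sum_k\mu_k(1-2/K)^k\le2\ep+\Or(2^{-n/40}).
\]
Hence $e^{-4r'/K}\le(1-2/K)^{r'}\le3\ep\le\sqrt\ep$, so $r'\ge\frac K8\log(1/\ep)$. Since $n\le c/\delta$, this is a contradiction for small $c$.
\end{proof}

The conductance of a chain is $\Phi=\min_{0<\pi(S)\le1/2}\sum_{x\in S,\,y\notin S}\pi(x)P(x,y)/\pi(S)$. The examples above have conductance $\Or(\delta)$, but small conductance is not the cause of the lower bound.

\begin{theorem}[No bottlenecks]\label{thm:cycle}
If an $(r,p)$-algorithm samples within $1/10$ of $\pi$ for every $P\in\mc C_{\rm sym}$ with $\Phi\ge c\sqrt\delta$, then $r\ge c/\delta$.
\end{theorem}

\begin{proof}
Let $Q$ be the simple random walk on $B=\mathbb Z/K\mathbb Z$, with $K=\lfloor\sqrt{c_0/\delta}\rfloor$, $a_0=0$ and $M=2$. Then $\lambda(Q)=1-\cos(2\pi/K)\ge8/K^2$, so $P^{\rm sym}\in\mc C_{\rm sym}$.

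Let $S\subset V$ with $|S|\le|V|/2$, and decompose $u=\one_S$ as $\bar u\circ h+g$ as before. Since $u$ is an indicator, $\norm g_1=2\norm g_2^2\le2\kappa^{-1}\mc E_G(u)$. Also
\[
m\sum_a|\bar u(a+1)-\bar u(a)|=\norm{\nabla(\bar u\circ h)}_1\le\mc E_G(u)+2\norm g_1 .
\]
It follows that
\[
|S|\le\big\|u-|S|/|V|\big\|_1\le\norm g_1+Km\sum_a|\bar u(a+1)-\bar u(a)|=\Or(K\mc E_G(u)).
\]
Thus $\Phi=\min_S\mc E_G(\one_S)/(12|S|)=\Omega(1/K)$, which is at least $c\sqrt\delta$.

Suppose that $r<c/\delta$. Apply \eqref{eq:working} to $\phi=1$ and to the eigenfunction $\phi(a)=\cos(2\pi a/K)$. As in the preceding proof, we get $\cos(2\pi/K)^{2r}\le3/10$. Hence $r=\Omega(K^2)$, a contradiction for small $c$.
\end{proof}

\begin{remark}[Existence and construction of lifts]
Every reversible chain has a lifted Markov chain with mixing time $\Or(\Phi^{-1}\log(1/\pi_{\min}))$ \cite{CLP99}. For the chains in Theorem~\ref{thm:cycle} this is $\Or(n\delta^{-1/2})$, as in \eqref{eq:conj}. When $\delta\ll n^{-2}$, these chains therefore have fast lifts that no quantum algorithm can implement with a comparable number of queries.
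\end{remark}

\subsection{Gibbs samplers}
Let $H=\sum_zH(z)\ket z\bra z$ be a diagonal Hamiltonian on $2n$ qubits, with values in $\{0,\dots,2n\}$ and given by an oracle for $z\mapsto H(z)$. Two queries implement $e^{itH}$ for any $t$, or a block encoding of $H/(2n)$. The Metropolis dynamics flips each spin at rate $\min\{1,e^{-\beta\Delta H}\}$. The Davies generator with the same weights is
\[
\mc L(X)=\sum_A\sum_\omega\min\{1,e^{-\beta\omega}\}\Big(A_\omega^*XA_\omega-\tfrac12\{A_\omega^*A_\omega,X\}\Big),
\]
where $A$ ranges over the single-site Pauli operators and $A_\omega$ is the component of $A$ that raises the energy by $\omega$.

\begin{theorem}[Gibbs states]\label{thm:gibbs}
Let $\beta=\log(8n)$ and $\delta\le c/n^2$. Consider an $(r,p)$-circuit with $r\le c/(n\delta)$ that acts on a fixed state and outputs $2n$ qubits. There is an $H$ as above whose Metropolis and Davies generators have gaps at least $\delta$, and for which the output has trace distance at least $1-2^{-cn}$ from $e^{-\beta H}/\tr e^{-\beta H}$.
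\end{theorem}

In particular, no black-box Gibbs sampler has cost $\mathrm{poly}(n,\beta,\norm H)\,\delta^{-1+\alpha}$ with $\alpha>0$.

\begin{proof}
\emph{Step 1: the Hamiltonian.} Take a good labeled cover of the base in Lemma~\ref{lem:far}, with $K$ to be chosen. For $v\in V$, join $\ell(v)$ to each of the six labels $\ell(vs_i^{\pm1})$ by changing the differing bits from left to right. Let $T_v\subset\Sigma$ be the union of these paths, and put
\[
S_v=(\{\ell(v)\}\times T_v)\cup(T_v\times\{\ell(v)\}),\qquad z_v=(\ell(v),\ell(v)),\qquad S=\bigcup_vS_v .
\]
Then $|S_v|\le13n$, and each point lies in at most two of the sets $S_v$. Each point of $S_v$ is joined to $z_v$ by a path in $S_v$ of length at most $n$. If $v'=vs_i$, then $(\ell(v),\ell(v'))\in S_v\cap S_{v'}$. Finally, $z_o$ is the zero string.

Set $H(z)=0$ for $z\in S$, and let $H(z)$ be the Hamming weight of $z$ otherwise. One round of queries to $H$ costs four rounds of queries to $f_{G,\ell}$, two for each half of $z$. With $w=e^{-\beta H}$ we have
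\begin{equation}\label{eq:offS}
\sum_{z\notin S}w(z)\le(1+1/(8n))^{2n}-1<1 .
\end{equation}

\emph{Step 2: the Metropolis gap.} The unnormalized Dirichlet form is
\[
\mc D(u)=\sum_{\{z,z'\}}\min\{w(z),w(z')\}\,(u(z)-u(z'))^2,
\]
where the sum is over the edges of the cube. Let $\mc D_v$ be the part that comes from edges inside $S_v$, so that $\sum_v\mc D_v\le2\mc D(u)$. By the Cauchy--Schwarz inequality, for $z\in S_v$ and $v'=vs_i$,
\[
(u(z)-u(z_v))^2\le n\mc D_v,\qquad(u(z_v)-u(z_{v'}))^2\le2n(\mc D_v+\mc D_{v'}).
\]
Subtract a constant so that $\sum_vu(z_v)=0$. The second inequality and Lemma~\ref{lem:poincare} give $\sum_vu(z_v)^2=\Or(Kn\mc D(u))$. The first then gives $\sum_{z\in S}u(z)^2=\Or(Kn^2\mc D(u))$.

For $z\notin S$, let $z^-$ be obtained by changing the first $1$ in $z$ to $0$. Then $w(z^-)\ge8n\,w(z)$, and each point equals $z^-$ for at most $2n$ points $z$. Using $u(z)^2\le2(u(z)-u(z^-))^2+2u(z^-)^2$, we find
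\[
\sum_{z\notin S}w(z)u(z)^2\le2\mc D(u)+\frac12\sum_zw(z)u(z)^2 .
\]
Consequently $\sum_zw(z)u(z)^2=\Or(Kn^2\mc D(u))$. The gap is thus at least $c_1/(Kn^2)$ for an absolute constant $c_1\in(0,1]$. We choose $K=\lfloor c_1/(n^2\delta)\rfloor$.

\emph{Step 3: the Davies gap.} The term of $\mc L$ belonging to each $A$ is self-adjoint and nonpositive for the GNS inner product of the Gibbs state. On diagonal matrices, $\mc L$ is twice the Metropolis generator. Their orthogonal complement consists of the matrices with zero diagonal, and is therefore invariant. The Pauli $Z$ terms together multiply $\ket z\bra{z'}$ by $-2$ times the Hamming distance of $z$ and $z'$. Hence $-\mc L\ge2$ on this complement, and the gap of $\mc L$ is at least $\delta$.

\emph{Step 4: the lower bound.} Measure the output in the standard basis, and consider the event that at least one half of $z$ lies in $\ell(F\times[m])$. Since $4r\le Kn/250$ for small $c$, Lemma~\ref{lem:far} applies to each half. So for some instance the event has probability $\Or(2^{-n/160})$. The event contains $S_v$ for every $v\in F\times[m]$. By \eqref{eq:offS}, its complement has Gibbs probability at most
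\[
\frac{13n\,m|B\setminus F|+1}{|V|}=\Or(n2^{-n/40}).
\]
This proves the bound on the trace distance.
\end{proof}

\section{Concluding remarks}
For reversible chains given by an oracle, the classical spectral gap bound on the cost of sampling is optimal among all quantum algorithms and black-box Lindbladians. A square-root speedup must use something beyond the gap and local access to the chain, such as a curvature condition, an annealing schedule or a coherent warm start. These are worst-case query bounds, and they do not decide whether an individual generator has an optimal lift. The following questions remain.
\begin{itemize}
\item The Hamiltonians in Theorem~\ref{thm:gibbs} are not given as sums of few-body terms. Does a generic speedup exist for explicit local Hamiltonians, where query arguments do not apply?
\item We have not optimized the range of $\delta$. What is the query complexity when $1/\delta$ is a larger power of the number of states, where algorithms such as \cite{Ape19} become effective?
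\item Our examples look like trees at all scales accessible to the algorithm. Which local geometric conditions, weaker than the intertwining condition of \cite{LL25}, permit optimal black-box lifts?
\end{itemize}

\appendix
\section{Auxiliary proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:markov}]
Put $m_0=2d^2M$, and let $\norm\cdot_\infty$ be the supremum norm on $[0,1/m_0]$. Markov's inequality for polynomials gives $\norm{A'}_\infty\le2d^2m_0\norm A_\infty$. Every point of the interval is within $M/(2m_0^2)$ of some $1/m$, with $m\ge m_0$ a multiple of $M$. Hence
\[
\norm A_\infty\le2+\frac{M}{2m_0^2}\,2d^2m_0\norm A_\infty=2+\frac12\norm A_\infty .
\]
Thus $\norm A_\infty\le4$ and $\norm{A'}_\infty\le16d^4M$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Let $S\subset[m]$ have size $k$ with $1\le k\le m/2$, and put $j=\lfloor k/100\rfloor$. If at most $k/100$ edges leave $S$, then its image under each of the two permutations has at most $j$ points outside $S$. These images are independent uniform $k$-sets, and at most $\binom kj\binom mj\le\binom mj^2$ such sets have this property. The probability that some $S$ of size $k$ has so few outgoing edges is therefore at most
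\[
\binom mj^4\binom mk^{-1}\le\Big(\frac{100em}k\Big)^{k/25}\Big(\frac km\Big)^k\le\Big(\frac km\Big)^{k/2}\le\sqrt{\frac km}\;2^{-(k-1)/2},
\]
where we used $100e\le2^9\le(m/k)^9$. The sum over $k$ is $\Or(m^{-1/2})$. Outside this event, the simple random walk on the $4$-regular multigraph has conductance $\Phi\ge1/400$. Cheeger's inequality $\lambda\ge\Phi^2/2$ \cite[Chapter 13]{LP17} gives the required estimate with constant $4\lambda\ge1/80000\ge\kappa$.
\end{proof}

\end{document}
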